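\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\title[Lattice Points in Hyperbolic Three-Space]{Lattice Points in Hyperbolic Three-Space Beyond the Lax--Phillips Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the images of the point $j$ under the Picard group in a hyperbolic ball of radius $\cosh^{-1}X$ and arbitrary centre $z$. By studying sums of Kloosterman sums indexed by the lattice vectors close to a line, we obtain the error term $O(X^{\frac{18}{13}+\epsilon})$, which improves the exponent $\frac32$ of Lax and Phillips. The exponent drops to $\frac43$ for all $z$ outside a set of Hausdorff dimension $\frac23$, and for every $z$ under the Lindel\"of hypothesis. The same bounds hold for integer points on any hyperboloid of signature $(1,3)$.
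\end{abstract}

\maketitle

\section{Introduction}

In~\cite{LP}, Lax and Phillips study the orbits of discrete groups in hyperbolic space. For the Picard group $\Gamma=\mathrm{PSL}_2(\Z[i])$ acting on $\HH^3=\{\zeta+tj:\zeta\in\mathbb{C},\,t>0\}$, their work gives
\begin{equation}\label{eq:LP}
\begin{split}
N_\Gamma(X;z,z')&:=\#\{\gamma\in\Gamma:\cosh d(z,\gamma z')\le X\}\\
&=\frac{2\pi X^2}{\vol(\Gamma\backslash\HH^3)}+O\big(X^{\frac32+\epsilon}\big).
\end{split}
\end{equation}
This is the three-dimensional counterpart of Selberg's exponent $\frac23$ in the hyperbolic circle problem. The error term is expected to be $O(X^{1+\epsilon})$.

Cherubini and Katsivelos~\cite{CK} record that the exponent $\frac32$ had not been lowered for any point or any group, and they lower it, conditionally, on average over the centre. For cocompact groups, square-root cancellation is studied in the recent preprints~\cite{CD,Voskou}. Lowry-Duda~\cite[Ch.~5]{LD} obtains power savings in the related problem of counting integer points on $x_1^2+\dots+x_{d-1}^2=x_d^2+h$.

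More is known about the prime geodesic theorem for $\mathrm{PSL}_2(\Z)$, where the general spectral exponent is $\frac34$. Iwaniec~\cite{Iwaniec} passed this barrier with the Kuznetsov formula. Luo and Sarnak~\cite{LS} reached $\frac7{10}$, and Soundararajan and Young~\cite{SY} reached $\frac{25}{36}$, or $\frac23$ under the Lindel\"of hypothesis. After work of Acosta Reche~\cite{AR}, Kaneko~\cite{Kaneko} obtained $\frac9{13}$ from the quadratic large sieve.

In this paper, we obtain savings of the same quality in~\eqref{eq:LP}, for the orbit of $j$ and a ball with any centre.

\begin{theorem}\label{thm:picard}
Let $\Gamma=\mathrm{PSL}_2(\Z[i])$. For every $z\in\HH^3$ and $\epsilon>0$, we have
\[
N_\Gamma(X;z,j)=\frac{2\pi X^2}{\vol(\Gamma\backslash\HH^3)}+O_{z,\epsilon}\big(X^{\frac{18}{13}+\epsilon}\big).
\]
The exponent $\frac{18}{13}$ may be replaced by $\frac43$ for all $z$ outside a set of Hausdorff dimension $\frac23$. Under the Lindel\"of hypothesis for quadratic Dirichlet $L$-functions, it may be replaced by $\frac43$ for every $z$.
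\end{theorem}

Theorem~\ref{thm:picard} is a special case of a result on quadrics. Let $q(x)=\frac12x^TAx$ be an integral quadratic form of signature $(1,3)$, and put $\langle x,x'\rangle=\frac12x^TAx'$. For an integer $h\neq0$ and a real vector $z$ with $q(z)=1$, let
\[
N_{q,h}(X;z):=\#\{x\in\Z^4:q(x)=h,\ 0<\langle x,z\rangle\le X\}.
\]
A sheet of $q=1$ is a model of $\HH^3$. The solutions $x$ represent points when $h>0$ and geodesic planes when $h<0$, and we are counting those which meet a ball about $z$.

We call $z$ \emph{Diophantine} if every nonzero $y\in\Z^4$ lies at distance $\gg_z\|y\|^{-5}$ from the line $\R z$. By Jarn\'ik's theorem, the remaining $z$ form a set of Hausdorff dimension $\frac23$. By Roth's theorem, every algebraic $z$ which is not proportional to a rational vector is Diophantine. For $\frac12\le\sigma<1$, we write $(\mathrm H_\sigma)$ for the statement that
\[
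\sum_{n\le U}\chi_d(n)\ll_\epsilon U^{\sigma}(|d|U)^\epsilon
\]
for all $U\geq 1$ and all negative fundamental discriminants $d$.

\begin{theorem}\label{thm:main}
Let $\mathfrak S$ be the singular series~\eqref{eq:singular}. For any $\epsilon>0$, we have
\[
N_{q,h}(X;z)=\frac{4\pi\mathfrak S}{|\det A|^{1/2}}X^2+O_{q,h,z,\epsilon}\big(X^{\theta+\epsilon}\big)
\]
in each of the following cases:
\begin{itemize}
\item[a.] $\theta=\frac{18}{13}$ and $z$ is arbitrary;
\item[b.] $\theta=\frac43$ and $z$ is Diophantine;
\item[c.] $\theta=\frac{9-2\sigma}{7-2\sigma}$, $z$ is arbitrary, and $(\mathrm H_\sigma)$ holds.
\end{itemize}
In cases a and c, the estimate is uniform for $z$ in compact sets.
\end{theorem}

The Lindel\"of hypothesis implies $(\mathrm H_{1/2})$, and the absence of zeros in $\operatorname{Re}s>\sigma$ implies $(\mathrm H_\sigma)$. Thus the half-plane $\operatorname{Re}s>\frac78$ announced in~\cite{OpenAI} gives $\theta=\frac{29}{21}$ for every $z$. The Riemann hypothesis for Dirichlet $L$-functions, announced in~\cite{Alpoge}, gives $\theta=\frac43$ for every $z$. Cases a and b depend on neither announcement.

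We do not reach the conjectured exponent $1$. Our method also needs the counted points to be all the solutions of $q(x)=h$, so it does not treat an arbitrary second point $z'$ in~\eqref{eq:LP}.

\section{Outline of Paper}

In \S\ref{sec:dual}, we apply a version of the delta method of Duke, Friedlander, and Iwaniec~\cite{DFI} and Heath-Brown~\cite{HBdelta} to a smoothed count. This produces a sum over moduli $c$ and dual vectors $y$. Since the cutoff involves only the linear form $\langle x,z\rangle$, the relevant $y$ lie in a thin tube about $\R z$. In \S\ref{sec:sums}, we express the exponential sums through Kloosterman sums of odd weight, for which there is no exceptional spectrum.

In \S\ref{sec:averages}, we prove two bounds which exploit the sum over $c$. The first uses the spectral large sieve and gives square-root cancellation over any set of vectors $y$. The second applies when the vectors lie on a rational line, and uses the quadratic large sieve. The value of cancellation over $c$ in the delta method for quaternary forms was shown, conditionally, in~\cite{BKS}. The passage to quadratic characters goes back to~\cite{Iwaniec,SY}, and the quadratic large sieve plays a similar role in~\cite{Kaneko}.

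In \S\ref{sec:sharp}, we combine these bounds by a geometric dichotomy. If a tube contains two independent lattice vectors, then the lattice is sparse in it and the first bound suffices. Otherwise its lattice vectors lie on one rational line, and the second bound is available too. This is why no condition on $z$ is needed.

Throughout, $e(x)=e^{2\pi ix}$, the parameter $X$ is large, $\epsilon$ is small, and
\[
T=X^{2/3},\qquad Z=X^\epsilon .
\]
We write $f\lessapprox g$ for $f\ll X^{O(\epsilon)}g$. Implied constants may depend on $q$, $h$, $\epsilon$, and a compact set containing $z$.

\section{A Dual Sum}\label{sec:dual}

We begin with a form of the delta symbol whose kernel is a Schwartz function.

\begin{lemma}\label{lem:delta}
There is a Schwartz function $\mathcal K$ on $\R^2$, satisfying $\int_\R\mathcal K(t,s)\,ds=1+O(|t|)$, and a number $\lambda_X=1+O(e^{-X})$, such that for $n\in\Z$,
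\[
\lambda_X\mathbf 1_{n=0}=\sum_{c\ge1}\frac1{cX}\,\mathcal K\Big(\frac cX,\frac n{cX}\Big)\sumstar_{a\bmod c}e\Big(\frac{an}c\Big).
\]
\end{lemma}

\begin{proof}
The radial function $\Psi(v)=(2\pi|v|^2-1)e^{-\pi|v|^2}$ on $\R^2$ has Fourier transform $-\Psi$. The dual of a planar lattice of covolume $1$ is a rotation of that lattice. Poisson summation therefore shows that the sum of $\Psi$ over the nonzero vectors of such a lattice is $-\Psi(0)=1$.

Put $\Omega(v)=\sum_{k\neq0}\Psi(kv)$. Poisson summation in $k$ gives
\[
\Omega(v)=1-\frac{2\pi}{|v|^3}\sum_{k\in\Z}k^2e^{-\pi k^2/|v|^2},
\]
so $\Omega$ extends to a Schwartz function with $\Omega(0)=1$. Grouping the vectors of the lattice $\{(c/X,X(c\alpha-a)):a,c\in\Z\}$ by lines, we find that
\[
\sum_{c\ge1}\sum_{(a,c)=1}\Omega\big(c/X,X(c\alpha-a)\big)=1-\Omega(0,X)=:\lambda_X
\]
for all real $\alpha$. Multiply by $e(n\alpha)$ and integrate over $[0,1]$. This gives the lemma with $\mathcal K(t,s)=\int_\R\Omega(t,\xi)e(s\xi)\,d\xi$.
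\end{proof}

Let $\Lambda=2A^{-1}\Z^4$ be the lattice dual to $\Z^4$ under $\langle\cdot,\cdot\rangle$. The form $q$ is negative definite on $z^\perp$. For $y\in\R^4$, we may therefore define
\[
y_0=\langle y,z\rangle,\qquad y_\perp=\sqrt{y_0^2-q(y)},\qquad |y|=\sqrt{y_0^2+y_\perp^2}.
\]
Then $|\cdot|$ is a Euclidean norm, and $y_\perp$ is the distance from $y$ to $\R z$.

Let $w$ be a smooth function supported in $[\frac14,2]$, with
\begin{equation}\label{eq:w}
w^{(i)}\ll_i T^i\quad(i\ge0),\qquad \int|w'(u)|\,du\ll1 .
\end{equation}
We study the smoothed count
\[
\Sigma(w):=\sum_{x\in\Z^4,\ q(x)=h}w\big(\langle x,z\rangle/X\big).
\]
Fix a smooth function $w_0$ supported in $[-\frac1{100},\frac1{100}]$ with $w_0(0)=1$, and put
\[
\Delta_c(s)=w_0(s)\frac Xc\,\mathcal K\Big(\frac cX,\frac{sX}c\Big),\qquad r=r(u,s)=\sqrt{u^2-s-hX^{-2}} .
\]
On the support of $w(u)w_0(s)$, we have $u/2\le r\le3$. For all $i,l,J\ge0$,
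\begin{equation}\label{eq:Delta}
(c\partial_c)^i\partial_s^l\Delta_c(s)\ll\Big(\frac Xc\Big)^{l+1}\Big(1+\frac cX\Big)^{-J}\Big(1+\frac{|s|X}c\Big)^{-J}.
\end{equation}

\begin{proposition}\label{prop:dual}
We have
\begin{equation}\label{eq:dual}
\lambda_X\Sigma(w)=\frac{4X^2}{|\det A|^{1/2}}\sum_{c\ge1}\sum_{y\in\Lambda}\frac{S_c(y)I_c(y)}{c^4},
\end{equation}
in which, writing $\eta=Xy_\perp/c$,
\begin{align*}
S_c(y)&=\sumstar_{a\bmod c}\ \sum_{x\in(\Z/c\Z)^4}e\Big(\frac{a(q(x)-h)+\langle x,y\rangle}c\Big),\\
I_c(y)&=\iint\Delta_c(s)\,w(u)\,e\Big(-\frac{Xuy_0}c\Big)\frac{\sin(2\pi\eta r)}{\eta}\,du\,ds .
\end{align*}
Moreover, for every $J\ge0$,
\begin{equation}\label{eq:decay}
I_c(y)\ll_J\Big(1+\frac cX\Big)^{-J}(1+y_\perp)^{-J}\Big(1+\frac{|y_0|}{Tc/X+y_\perp}\Big)^{-J}.
\end{equation}
\end{proposition}

\begin{proof}
Insert the factor $w_0((q(x)-h)/X^2)$, apply Lemma~\ref{lem:delta} with $n=q(x)-h$, and use Poisson summation in each class modulo $c$. In the resulting integral write $x=X(uz+\mathbf v)$ with $\mathbf v\in z^\perp$. Then $dx=4|\det A|^{-1/2}X^4\,du\,d\mathbf v$, and $s=(q(x)-h)/X^2$ corresponds to $|\mathbf v|=r$. In polar coordinates, $r^2\,dr=\frac r2|ds|$, and the integral over the unit sphere is $2\sin(2\pi\eta r)/(\eta r)$. This gives~\eqref{eq:dual}.

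The first factor in~\eqref{eq:decay} comes from~\eqref{eq:Delta}. Since $|\partial_sr|\asymp1$, each integration by parts in $s$ gains a factor $(X/c)/\eta=1/y_\perp$. Each integration by parts in $u$ gains $(T+\eta)c/(X|y_0|)$. The geometric mean of these two bounds gives~\eqref{eq:decay}.
\end{proof}

\section{The Exponential Sums}\label{sec:sums}

Put $L=2|\det A|$, so that $Lq(y)/4\in\Z$ for $y\in\Lambda$. Let $\varrho$ be the Weil representation attached to $q$, with standard basis $(\mathfrak e_\mu)$ indexed by $A^{-1}\Z^4/\Z^4$. As the rank is even, $\varrho$ is a representation of $\mathrm{SL}_2(\Z/L\Z)$. As the signature is $(1,3)$, we have $\varrho(-I)\mathfrak e_\mu=-\mathfrak e_{-\mu}$. Shintani's formula~\cite[Proposition~1.6]{Shintani} (see also~\cite[\S1.1]{Bruinier}) states that for $\gamma=(\begin{smallmatrix}a&b\\c&d\end{smallmatrix})\in\mathrm{SL}_2(\Z)$ with $c>0$,
\[
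\sum_{x\in(\Z/c\Z)^4}e\Big(\frac{aq(x)+\langle x,y\rangle+dq(y)/4}c\Big)=c^2\psi_y(\gamma),
\]
where $\psi_y(\gamma)$ is a fixed constant times the $\mathfrak e_0$-coordinate of $\varrho(\gamma)\mathfrak e_{-y/2}$. In particular, $\psi_y$ is a function on $\mathrm{SL}_2(\Z/L\Z)$ which depends only on $y\bmod2\Z^4$, and $\psi_y(-\gamma)=-\psi_y(\gamma)$.

For a function $\psi$ on $\mathrm{SL}_2(\Z/L\Z)$, define
\[
\Kl_\psi(m,n;c)=\sum_{\substack{a,d\bmod cL\\ ad\equiv1\bmod c}}\psi\begin{pmatrix}a&(ad-1)/c\\c&d\end{pmatrix}e\Big(\frac{ma+nd}{cL}\Big).
\]
Averaging Shintani's formula over the $L^2$ lifts of $(a,d)$ from $c$ to $cL$ gives
\begin{equation}\label{eq:SKl}
S_c(y)=c^2L^{-2}\Kl_{\psi_y}\big(-Lh,-Lq(y)/4;c\big).
\end{equation}

\begin{lemma}\label{lem:weil}
Uniformly in $y\in\Lambda$, we have $S_c(y)\ll c^{5/2+\epsilon}$. If $q(y)=0$, then $S_c(y)\ll c^2$.
\end{lemma}

\begin{proof}
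It suffices to bound $\Kl_\psi(m,n;c)$ when $m=-Lh$ and $\psi$ is the indicator of one class $(\begin{smallmatrix}a_0&b_0\\c_0&d_0\end{smallmatrix})$, with $c\equiv c_0\bmod L$. The conditions of summation are then
\[
a\equiv a_0,\quad d\equiv d_0\pmod L,\qquad ad\equiv1+b_0c\pmod{cL},
\]
and the sum factors over the prime powers $p^l\,\|\,cL$. The factors with $p\nmid c$ have bounded product.

Suppose that $p\mid c$ and $p^v\,\|\,L$. Then $1+b_0c$ is a unit, so $a$ determines $d$, and the condition on $d$ modulo $p^v$ follows from that on $a$. We detect the latter with additive characters. The local factor is then at most the maximum over $k$ of the classical Kloosterman sums $|S(m'+kp^{l-v},n';p^l)|$, where $m',n'$ are unit multiples of $m,n$. Since $(m'+kp^{l-v},p^l)\le p^v(m,p^l)$, Weil's bound gives the first claim. When $n=0$ these are Ramanujan sums of size at most $p^v(m,p^l)$, which gives the second.
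\end{proof}

\begin{lemma}\label{lem:cusps}
Suppose that $\psi(-\gamma)=-\psi(\gamma)$. Then $\Kl_\psi(m,n;c)$ is a fixed finite linear combination of Kloosterman sums $S_{\infty\mathfrak b}(m,n;cL)$ for $\Gamma_0(L^2)$, attached to odd characters modulo $L$ and singular cusps $\mathfrak b$.
\end{lemma}

\begin{proof}
Let $D$ be the diagonal subgroup of $\mathrm{SL}_2(\Z/L\Z)$. By linearity, we may assume that $\psi$ is supported on one coset $D\gamma_0$, with $\gamma_0\in\mathrm{SL}_2(\Z)$, and that $\psi(\operatorname{diag}(t^{-1},t)\gamma_0)=\overline\chi(t)$ for an odd character $\chi$. The conjugation
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto\begin{pmatrix}a&b/L\\cL&d\end{pmatrix}
\]
takes the preimage of $D$ onto $\Gamma_0(L^2)$. The matrix $\gamma_0(\begin{smallmatrix}1&k\\0&1\end{smallmatrix})\gamma_0^{-1}$ is diagonal modulo $L$ exactly when $L\mid k$, and it is then the identity modulo $L$. Hence the image of $\gamma_0$ is a scaling matrix for a cusp $\mathfrak b$ which is singular for $\chi$. With this scaling matrix, the definitions of $\Kl_\psi(m,n;c)$ and $S_{\infty\mathfrak b}(m,n;cL)$ coincide.
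\end{proof}

\section{Averages over the Modulus}\label{sec:averages}

\subsection{A Spectral Average}

We quote the Kuznetsov formula and the large sieve of Deshouillers and Iwaniec~\cite{DI} in the form given by Drappeau~\cite[Lemma~4.5 and Proposition~4.7]{Drappeau}. Fix a level, an odd character, and a singular cusp $\mathfrak b$. Write $\int d\varpi$ for the sum over orthonormal bases of weight one Maass cusp forms and of holomorphic cusp forms of odd weights $k\ge3$, together with the integral over the Eisenstein series. The weight one Laplacian is bounded below by $\frac14$, so the spectral parameters $t_\varpi$ are real. For holomorphic forms we put $t_\varpi=k$.

For $m,n\ge1$ and $\phi\in C_c^\infty(0,\infty)$, we have
\begin{equation}\label{eq:kuz}
\sum_{c}\frac{S_{\infty\mathfrak b}(m,\pm n;c)}c\,\phi\Big(\frac{4\pi\sqrt{mn}}c\Big)=\int\phi^\pm(\varpi)\,\overline{\rho_{\varpi\infty}(m)}\rho_{\varpi\mathfrak b}(\pm n)\,d\varpi .
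\end{equation}
For holomorphic forms, $\phi^+=4i^k\int J_{k-1}(x)\phi(x)\frac{dx}x$ and $\phi^-=0$. Otherwise, with $t=t_\varpi$,
\begin{align*}
\phi^+&=\frac{2\pi it}{(1+|t|)\sinh\pi t}\int_0^\infty\big(J_{2it}(x)+J_{-2it}(x)\big)\phi(x)\frac{dx}x,\\
\phi^-&=-8i\cosh\pi t\int_0^\infty K_{2it}(x)\phi(x)\frac{dx}x .
\end{align*}
Here $\rho_{\varpi\mathfrak b}(\pm n)$ is the Fourier coefficient of~\cite{Drappeau} multiplied by $(n\Gamma(k))^{1/2}$ in the holomorphic case, and by $(n(1+|t|)^{\pm1}/\cosh\pi t)^{1/2}$ otherwise. In this normalization, the large sieve states that for $P\ge1$ and any singular cusp,
\begin{equation}\label{eq:sieve}
\int_{|t_\varpi|\le P}\Big|\sum_{n\asymp M}a_n\rho_{\varpi\mathfrak b}(\pm n)\Big|^2d\varpi\ll\big(P^2+M^{1+\epsilon}\big)\sum_n|a_n|^2 .
\end{equation}

\begin{proposition}\label{prop:spectral}
Let $1\le C\le X^2$ and $1\ll M\ll C^2$. Let $\mathcal Y\subset\Lambda$ be a finite set on which $|q(y)|\asymp M$ and on which $q$ takes each value at most $R$ times. Let $\alpha\in\R$, $F\asymp1+|\alpha|\sqrt M/C$, and $1\le B\ll F$. Suppose that each $g_y$ is smooth and supported in $[C/2,2C]$, with $g_y^{(i)}\ll_i(B/C)^i$. Then
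\[
\sum_{y\in\mathcal Y}\sum_c\frac{S_c(y)}{c^3}\,e\Big(\frac{\alpha|q(y)|^{1/2}}c\Big)g_y(c)\lessapprox\big(F+\sqrt M\big)\sqrt{BR\,|\mathcal Y|}.
\]
\end{proposition}

\begin{proof}
We fix $y\bmod2\Z^4$ and the sign of $q(y)$, and apply~\eqref{eq:SKl} and Lemma~\ref{lem:cusps}. After taking complex conjugates if $h>0$, the Kloosterman sums have arguments $L|h|$ and $\pm L|q(y)|/4$. The variable in~\eqref{eq:kuz} is thus $x=2\pi|hq(y)|^{1/2}/c$, which has size $x_0:=\sqrt M/C\ll1$.

By Mellin inversion and Plancherel's theorem, we may write
\begin{equation}\label{eq:mellin}
\begin{gathered}
g_y(c)=V(x/x_0)\int_\R a_y(\tau)(x/x_0)^{i\tau}\,d\tau,\\
\int_\R|a_y(\tau)|^2(1+|\tau|/B)^6\,d\tau\ll1,
\end{gathered}
\end{equation}
where $V\in C_c^\infty(0,\infty)$ is fixed. For each $\tau$, we apply~\eqref{eq:kuz} to
\[
\phi(x)=V(x/x_0)(x/x_0)^{i\tau}e(F'x/x_0),
\]
in which $F'$ is independent of $y$ and $1+|F'|\asymp F$.

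We next bound the transforms. For real $\vartheta$ and integers $l\ge0$,
\[
\int_0^\infty V(v)v^{2l+i\vartheta}e(F'v)\frac{dv}v\ll e^{O(l)}F^{-\frac12}\Big(1+\frac{|\vartheta|}F\Big)^{-10}.
\]
This follows from the second derivative test in the variable $\log v$ when $\vartheta\ll F$, and from integration by parts otherwise. Write $K_{2it}=\frac{\pi(I_{-2it}-I_{2it})}{2i\sinh2\pi t}$ and expand the Bessel functions $J_{\pm2it}$ and $I_{\pm2it}$ in power series. Since $x_0\ll1$ and $|\Gamma(l+1+2it)|\gg l!\,|t|^{1/2}e^{-\pi|t|}$, we obtain
\[
\phi^\pm\ll(|t|F)^{-\frac12}\Big(1+\frac{|t|}U\Big)^{-10},\qquad U:=F+|\tau|,
\]
for $|t|\ge1$. Trivial estimates give $\phi^\pm\ll\log X$ for $|t|\le1$, and $\phi^+\ll e^{O(k)}/\Gamma(k)$ in the holomorphic case.

Now split the spectrum into dyadic ranges, and apply Cauchy--Schwarz and~\eqref{eq:sieve} to both Fourier coefficients. The total for a given $\tau$ is
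\[
\lessapprox\Big(\frac UF\Big)^{\frac12}\big(U+\sqrt M\big)\Big(R\sum_y|a_y(\tau)|^2\Big)^{\frac12}.
\]
As $B\ll F$, the product of the first two factors is $O((1+|\tau|/B)^{3/2}(F+\sqrt M))$. We integrate over $\tau$, using Cauchy--Schwarz, the bound in~\eqref{eq:mellin}, and $\int(1+|\tau|/B)^{-3}d\tau\ll B$.
\end{proof}

\subsection{An Average Along a Rational Line}

Heath-Brown's quadratic large sieve~\cite[Corollary~3]{HBsieve} states that
\begin{equation}\label{eq:HB}
\sum_{|d|\le D}\Big|\sum_{n\le U}a_n\chi_d(n)\Big|^2\ll(DU)^\epsilon\,U(D+U)\max_n|a_n|^2,
\end{equation}
where $d$ runs over fundamental discriminants. We need the following consequence.

\begin{lemma}\label{lem:sixth}
Put $\mathcal M(d)=\max_{1\le U\le2C}U^{-1/2}|\sum_{n\le U}\chi_d(n)|$. Then
\[
\sum_{|d|\le D}\mathcal M(d)^6\ll(CD)^\epsilon(D+C^3).
\]
\end{lemma}

\begin{proof}
At the cost of a logarithm, we restrict the maximum to $U_0/2\le U\le U_0$. By Fourier inversion,
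\[
\Big|\sum_{n\le U}\chi_d(n)\Big|\le\int_0^1\Big|\sum_{n\le U_0}\chi_d(n)e(n\xi)\Big|\min\big(U_0,\|\xi\|^{-1}\big)\,d\xi .
\]
Apply Minkowski's inequality, and then apply~\eqref{eq:HB} to the cube of the inner sum.
\end{proof}

\begin{proposition}\label{prop:line}
Let $\nu\in\Lambda$ be primitive with $q(\nu)>0$. Let $\frac12\le K\le X^2$ and $1\le C\le X^2$, and put $H=ZC/K$. Suppose that $\beta\in\R$ satisfies
\[
1\le H\le|\beta|/2\le X^3,\qquad\beta^2>4|h|q(\nu).
\]
Let $W(t,c)$ be smooth and supported in $[\frac12,2]\times[C/2,2C]$, with $\partial_t^i\partial_c^lW\ll C^{-l}$. Then
\[
\sum_{k}\sum_c\frac{S_c(k\nu)}{c^3}\,e\Big(-\frac{k\beta}c\Big)W\Big(\frac kK,c\Big)\lessapprox KH^{\frac56}\Big(1+\frac{|\beta|^{1/3}}{C^{1/2}}\Big).
\]
Under $(\mathrm H_\sigma)$, the same sum is $\lessapprox KHC^{\sigma-1}$.
\end{proposition}

\begin{proof}
We sort $x$ by the value of $\langle x,\nu\rangle$, and write
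\begin{gather*}
S_c(k\nu)=\sum_{n\bmod c}E_c(n)e\Big(\frac{kn}c\Big),\\
E_c(n)=\sumstar_{a\bmod c}\ \sum_{\substack{x\bmod c\\ \langle x,\nu\rangle\equiv n}}e\Big(\frac{a(q(x)-h)}c\Big).
\end{gather*}
The sum $E_c(n)$ is multiplicative in $c$. Fourier inversion and Lemma~\ref{lem:weil} give $E_c(n)\ll c^{5/2+\epsilon}$. By Poisson summation in $k$, the sum in the proposition equals
\begin{equation}\label{eq:poisson}
\frac KC\sum_{n\in\Z}\sum_c\frac{E_c(n)}{c^2}g_n(c),\qquad g_n(c)=\frac Cc\,\widehat W\Big(\frac{K(\beta-n)}c,c\Big),
\end{equation}
where the Fourier transform is taken in the first variable. The terms with $|n-\beta|>H$ are negligible, and $g_n$ has total variation $O(1)$.

For the remaining $n$, the integer $D_n=(n^2-hq(\nu))\det A$ is negative and is $O(\beta^2)$. Let $d_n$ be the discriminant of $\mathbb{Q}(\sqrt{D_n})$. Call a prime \emph{good} if it does not divide the nonzero integer $P_n=L^2q(\nu)D_n$. For good $p$ we have $\Z_p^4=\Z_p\nu\oplus\nu^\perp$, and the condition $\langle x,\nu\rangle=n$ gives
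\[
q(x)-h=\frac{n^2-hq(\nu)}{q(\nu)}+q(x'),\qquad x'\in\nu^\perp .
\]
The first term is a unit. The Gram determinant of $\nu^\perp$ is $q(\nu)\det A$, up to the square of a unit. Diagonalizing and evaluating the four quadratic Gauss sums, three over $x'$ and one over $a$, we find that
\[
E_p(n)=p^2\chi_{d_n}(p),\qquad E_{p^l}(n)=0\quad(l\ge2).
\]

Write $c^{-2}E_c(n)=(b*\chi_{d_n})(c)$. The Euler factor of $b$ at a good prime is $1-p^{-2s}$, and $b(m)\ll m^{1/2+\epsilon}$ in general. There are $\lessapprox1$ integers up to $2C$ composed of primes dividing $P_n$. Hence $\sum_{m\le2C}|b(m)|m^{-1/2}\lessapprox1$, and partial summation bounds~\eqref{eq:poisson} by
\begin{equation}\label{eq:Msum}
\lessapprox KC^{-\frac12}\sum_{|n-\beta|\le H}\mathcal M(d_n).
\end{equation}
Under $(\mathrm H_\sigma)$ we have $\mathcal M(d_n)\lessapprox C^{\sigma-1/2}$, which gives the second claim.

Finally, if $d_n=d$, then $4(\det A)n^2-df^2=4hq(\nu)\det A$ for some integer $f$. An equation $an^2+bf^2=m$ with $abm\neq0$ has $O((|abm|P)^\epsilon)$ solutions with $|n|,|f|\le P$; see~\cite[Lemma~3.5]{VW}. So each $d$ occurs $\lessapprox1$ times in~\eqref{eq:Msum}. The first claim now follows from H\"older's inequality and Lemma~\ref{lem:sixth}.
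\end{proof}

\section{Sharp Cutoff Result}\label{sec:sharp}

We now estimate~\eqref{eq:dual}. Fix $\theta$ as in one of the cases of Theorem~\ref{thm:main}, and note that $\theta\ge\frac43$.

\subsection{The Main Term}

By Lemma~\ref{lem:weil}, the singular series
\begin{equation}\label{eq:singular}
\mathfrak S:=\sum_{c\ge1}c^{-4}S_c(0)
\end{equation}
converges absolutely. We have $\int\Delta_c(s)\,ds=1+O(c/X)$ and $r=u+O(|s|+X^{-2})$. Together with~\eqref{eq:Delta}, this gives $I_c(0)=2\pi\int uw(u)\,du+O(\min(1,c/X))$. The terms with $y=0$ in~\eqref{eq:dual} therefore contribute
\begin{equation}\label{eq:mainterm}
\frac{8\pi\mathfrak S X^2}{|\det A|^{1/2}}\int uw(u)\,du+O(X\log X).
\end{equation}

\subsection{Dyadic Blocks}

Let $\omega$ be smooth and supported in $[\frac12,2]$, with $\sum_{l\in\Z}\omega(t/2^l)=1$ for $t>0$. We split the terms with $y\neq0$ into blocks
\[
\mathcal S=X^2\sum_{c}\sum_{y\in\Lambda}\frac{S_c(y)I_c(y)}{c^4}\,\omega\Big(\frac cC\Big)\omega\Big(\frac{|y|}Y\Big)\omega\Big(\frac{\sqrt{1+y_\perp^2/\delta^2}}B\Big),\qquad\delta:=\frac CX,
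\]
where $C,B\ge1$ and $Y\gg1$ are powers of $2$. By~\eqref{eq:decay}, we may discard all blocks except those with
\begin{equation}\label{eq:ranges}
B\delta\ll Z,\qquad Y\ll Z(T\delta+Z).
\end{equation}
There are $O(\log^3X)$ of these, and we will show that each is $\lessapprox X^\theta$.

Call a function $G(y,c)$ \emph{flat} if it is supported where the three cutoffs above are supported, and if $(t\partial_t)^i(c\partial_c)^lG(ty,c)\ll_{i,l}1$ for $t>0$. Define
\[
\mathcal T=\sup\bigg|\sum_{y\in\Lambda}\sum_c\frac{S_c(y)}{c^3}\,e\Big(-\frac{X(uy_0+vy_\perp)}c\Big)G(y,c)\bigg|.
\]
The supremum is over $u\in[\frac14,2]$, $|v|\le3$, and flat $G$ with suitable fixed implied constants.

\begin{lemma}\label{lem:block}
We always have $\mathcal S\ll X\mathcal T$. If $Y>100B\delta$, then $\mathcal S\ll X\mathcal T/(YB)$.
\end{lemma}

\begin{proof}
If $B\le4$, then $\eta\ll1$, and we regard $\sin(2\pi\eta r)/\eta$ as part of the amplitude. If $B\ge8$, then $\eta\asymp B$, and we split the sine into two exponentials. In either case, the $u$-integral in $I_c(y)$ is a sum of at most two integrals
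\begin{equation}\label{eq:uint}
\frac1B\int w(u)\,G_0(u,s,y,c)\,e\Big(-\frac{X(uy_0+vy_\perp)}c\Big)du,\qquad v\in\{0,r,-r\},
\end{equation}
where $G_0$ and $\partial_uG_0$ become flat after multiplication by the cutoffs. By~\eqref{eq:Delta}, so does $\delta(1+|s|/\delta)^2\Delta_c(s)$. Taking the integrals over $u$ and $s$ outside the sums, we obtain $\mathcal S\ll X^2\mathcal T/(CB)$. If $Y\le100B\delta$, then $1/B\ll\delta$, so this is $O(X\mathcal T)$.

Suppose that $Y>100B\delta$. Then $y_\perp\le Y/50$ and $|y_0|\ge Y/3$. Since $|\partial_uv|\le2$, we have $|y_0+y_\perp\partial_uv|\asymp Y$. One integration by parts turns~\eqref{eq:uint} into
\[
\frac c{2\pi iXB}\int\partial_u\Big(\frac{w\,G_0}{y_0+y_\perp\partial_uv}\Big)e\Big(-\frac{X(uy_0+vy_\perp)}c\Big)du .
\]
After multiplication by the cutoffs, the amplitude is $(|w|+|w'|)\delta/(YB)$ times a flat function. By~\eqref{eq:w}, we obtain $\mathcal S\ll X\mathcal T/(YB)$, which is also $O(X\mathcal T)$.
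\end{proof}

\subsection{Short Vectors}

Suppose that $Y\le Z^3$. There are $\lessapprox1$ vectors $y$, and we treat them one at a time. If $q(y)=0$ or $C\le X^{2/3}$, then Lemma~\ref{lem:weil} shows that $y$ contributes $\lessapprox X^{1/3}$ to $\mathcal T$. Otherwise, Proposition~\ref{prop:spectral} with $\mathcal Y=\{y\}$ and $B=1$ bounds its contribution by $\lessapprox1+X/C\ll X^{1/3}$. Hence $\mathcal S\lessapprox X^{4/3}$.

\subsection{Long Vectors}

Suppose that $Y>Z^3$, and put $F=Y/\delta$. By~\eqref{eq:ranges}, we have $Y>100B\delta$ and
\[
Z^2B\ll F\ll ZT .
\]
Let $\mathcal Y$ be the set of $y\in\Lambda$ with $Y/2\le|y|\le2Y$ and $y_\perp\le2B\delta$. On this set, $q(y)\asymp Y^2$ and $0\le|y_0|-q(y)^{1/2}\le y_\perp\ll Z$. In particular, $q$ takes each value $O(Z^4)$ times.

We separate the vectors with $\pm y_0>0$ and apply Proposition~\ref{prop:spectral} with $M=Y^2$, $\alpha=\mp uX$, and
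\[
g_y(c)=G(y,c)\,e\Big(-\frac{X\big(u(y_0\mp q(y)^{1/2})+vy_\perp\big)}c\Big).
\]
The last phase is $O(B)$, and $Y=FC/X\ll\min(C,ZF)$, so the hypotheses are met. We obtain $\mathcal T\lessapprox F\sqrt{B|\mathcal Y|}$. Lemma~\ref{lem:weil} gives the alternative bound $\mathcal T\lessapprox C^{1/2}|\mathcal Y|$. By Lemma~\ref{lem:block},
\begin{equation}\label{eq:two}
\mathcal S\lessapprox\frac X\delta\Big(\frac{|\mathcal Y|}B\Big)^{\frac12}\qquad\text{and}\qquad\mathcal S\lessapprox\frac{XC^{1/2}|\mathcal Y|}{YB}.
\end{equation}

Consider the tube $\mathcal C=\{y:|y_0|\le2Y,\ y_\perp\le2B\delta\}$, which contains $\mathcal Y$. Let $\mathcal V$ be the span of $\mathcal C\cap\Lambda$. We may assume that $\mathcal Y$ is nonempty, so $\mathcal V\neq0$.

\subsubsection*{The case $\dim\mathcal V\ge2$}

If the lattice points in a symmetric convex body span the ambient space, then their number is at most a constant times the volume divided by the covolume. This follows from Minkowski's second theorem. The lattice $\Lambda\cap\mathcal V$ has covolume $\gg1$, because $\Lambda$ is fixed. The section $\mathcal C\cap\mathcal V$ has volume $O(Y(B\delta)^{\dim\mathcal V-1})$. Thus $|\mathcal Y|\ll Z^2YB\delta$, and the first bound in~\eqref{eq:two} gives
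\[
\mathcal S\lessapprox XF^{\frac12}\lessapprox X^{\frac43}.
\]

\subsubsection*{The case $\dim\mathcal V=1$}

Let $\nu$ generate $\Lambda\cap\mathcal V$, and put $Q=|\nu|\gg1$ and $K=Y/Q\ge\frac12$. Then $|\mathcal Y|\ll K$, and~\eqref{eq:two} becomes
\begin{align}
\mathcal S&\lessapprox X^{\frac32}F^{\frac12}(CQB)^{-\frac12},\label{eq:A}\\
\mathcal S&\lessapprox XC^{\frac12}(QB)^{-1}.\label{eq:B}
\end{align}
Their geometric mean is
\begin{equation}\label{eq:AB}
\mathcal S\lessapprox X^{\frac54}F^{\frac14}(QB)^{-\frac34}.
\end{equation}

We may also apply Proposition~\ref{prop:line} to the positive multiples of $\nu$, with $\beta=X(u\nu_0+v\nu_\perp)$ and $W(t,c)=G(tK\nu,c)$, and likewise to those of $-\nu$. Indeed, $\nu_\perp\ll Q/Z^2$, so $q(\nu)\asymp Q^2$ and $|\beta|\asymp QX$. Moreover, $H=ZQX/F$ satisfies $1\le H\ll QX/Z$. We now distinguish the three cases of the theorem.

\begin{itemize}
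\item[a.] If $C^{1/2}\le QX^{1/3}$, then~\eqref{eq:B} gives $\mathcal S\lessapprox X^{4/3}$. Otherwise $|\beta|^{1/3}\ll C^{1/2}$, and Proposition~\ref{prop:line} and Lemma~\ref{lem:block} give
\[
\mathcal S\lessapprox XQ^{-1}H^{\frac56}\lessapprox X^{\frac{11}6}F^{-\frac56}.
\]
Combining this with~\eqref{eq:AB}, we obtain
\[
\mathcal S\lessapprox\big(X^{\frac54}F^{\frac14}\big)^{\frac{10}{13}}\big(X^{\frac{11}6}F^{-\frac56}\big)^{\frac3{13}}=X^{\frac{18}{13}}.
\]

\item[b.] Suppose that $z$ is Diophantine. As $\Lambda$ is commensurable with $\Z^4$, we have $\nu_\perp\gg_zQ^{-5}$. Since $K\nu_\perp\ll B\delta$, it follows that $F\ll_zBQ^6\le(QB)^6$. Then~\eqref{eq:AB} gives
\[
\mathcal S\lessapprox X^{\frac54}F^{\frac18}\lessapprox X^{\frac43}.
\]

\item[c.] Under $(\mathrm H_\sigma)$, Proposition~\ref{prop:line} gives $\mathcal S\lessapprox X^2F^{-1}C^{\sigma-1}$. Multiply this by the square of~\eqref{eq:A} and by the $(4-2\sigma)$-th power of~\eqref{eq:B}. The powers of $F$ and $C$ cancel, leaving
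\[
|\mathcal S|^{7-2\sigma}\lessapprox X^{9-2\sigma}.
\]
\end{itemize}

Every block is therefore $\lessapprox X^\theta$. Together with~\eqref{eq:mainterm}, this proves the following smoothed estimate.

\begin{theorem}\label{thm:smooth}
In each case of Theorem~\ref{thm:main}, and for any $w$ supported in $[\frac14,2]$ which satisfies~\eqref{eq:w}, we have
\[
\Sigma(w)=\frac{8\pi\mathfrak SX^2}{|\det A|^{1/2}}\int uw(u)\,du+O\big(X^{\theta+\epsilon}\big).
\]
\end{theorem}

\subsection{Removing the Smoothing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $w_-\le\mathbf 1_{(1/2,1]}\le w_+$ which satisfy~\eqref{eq:w} and $\int(w_+-w_-)\ll1/T$. Since $X^2/T=X^{4/3}$, Theorem~\ref{thm:smooth} gives
\[
N_{q,h}(X;z)-N_{q,h}(X/2;z)=\frac{3\pi\mathfrak S}{|\det A|^{1/2}}X^2+O\big(X^{\theta+\epsilon}\big).
\]
Summing this estimate over $X,X/2,X/4,\dots$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:picard}]
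Let $q$ be the determinant on the lattice of Hermitian matrices $x=(\begin{smallmatrix}a&b\\\overline b&d\end{smallmatrix})$ with $a,d\in\Z$ and $b\in\Z[i]$. We identify $\HH^3$ with the positive Hermitian matrices of determinant $1$ by
\[
\zeta+tj\mapsto\frac1t\begin{pmatrix}|\zeta|^2+t^2&\zeta\\\overline\zeta&1\end{pmatrix}.
\]
Then $j$ is the identity matrix, $\Gamma$ acts by $x\mapsto\gamma x\overline\gamma^T$, and $\cosh d(x,z)=\langle x,z\rangle$.

Any positive integral $x$ of determinant $1$ is equivalent to one with $a\le d$ and $|b|^2\le a^2/2$. This forces $a^2\le2$, so that $x$ is equivalent to the identity. The stabilizer of the identity in $\Gamma$ has order $4$. Hence
\[
N_\Gamma(X;z,j)=4N_{q,1}(X;z).
\]
Theorem~\ref{thm:main} gives the error terms, and comparison with~\eqref{eq:LP} identifies the leading constant.
\end{proof}

\begin{remark}
The constant can also be checked directly. Here $\det A=-4$, and the local densities are $\frac34$ at $p=2$ and $1-\chi_{-4}(p)p^{-2}$ at odd $p$. The leading constant is therefore $6\pi/L(2,\chi_{-4})$, which agrees with $\vol(\Gamma\backslash\HH^3)=L(2,\chi_{-4})/3$.
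\end{remark}

\begin{remark}
For any Bianchi group $\Gamma$, the positive integral Hermitian matrices of determinant $h$ fall into finitely many classes, represented by points $z_1,\dots,z_m\in\HH^3$. Theorem~\ref{thm:main} gives the same error terms for $\sum_iN_\Gamma(X;z,z_i)/|\Gamma_{z_i}|$. When $m>1$, our argument does not separate the individual classes.
\end{remark}

\end{document}
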